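\documentclass[letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}

\title{Optimal Approximate Counting of Even Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Censor-Hillel, Even and Vassilevska Williams [ICALP'24] approximate the number $t$ of $h$-cycles in an $n$-vertex graph in the time of an $n\times n/t^{1/(h-2)}\times n$ matrix product. They prove a matching conditional lower bound for directed graphs and for odd $h$. We settle the remaining case, that of even cycles in undirected graphs.

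For every even $h=2k$ we give a $(1\pm\eps)$-approximation algorithm that uses no fast matrix multiplication and runs in $\tO(n^2)$ time for all $t$. Given access to the adjacency matrix, it becomes sublinear as $t$ grows. For $k\geq3$ its running time is
\[
\tO\left(\min\left\{n^2,\ \frac{n^k(t/n)^{1/(2k-2)}}{t}+\frac{n^{k/2+1}}{\sqrt t}+\frac{n^2}{t^{1/k}}\right\}\right),
\]
and for $k=2$ the first summand is replaced by $n^{5/2}/t$. We prove unconditionally that this is optimal up to polylogarithmic factors, for every $k$ and every $t$.

Along the way we list all $2k$-cycles in $\tO(n^2+t)$ time, which answers a question of Jin, Vassilevska Williams and Zhou [SOSA'24].
\end{abstract}

\tableofcontents

\section{Introduction}

Estimating the number of copies of a pattern in a graph should get easier when the copies are plentiful. T\v{e}tek \cite{Tet22} showed that algorithms based on matrix multiplication can benefit from this: he approximates the number $t$ of triangles in $\tO(n^\omega/t^{\omega-2}+n^2)$ time. Censor-Hillel, Even and Vassilevska Williams \cite{CEV24} improved his bound and extended it to cycles of any fixed length $h$. Their running time is
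\begin{equation}\label{eq:cev}
\tO\big(\MM(n,\,n/t^{1/(h-2)},\,n)\big),
\end{equation}
where $\MM(a,b,c)$ is the cost of an $a\times b$ by $b\times c$ matrix product. They later extended the approach to cliques, dominating sets and $k$-SUM \cite{CEV25}. With the recent bounds $\omega\leq9/4$ \cite{Ope26} and $\alpha\geq1/2$ \cite{Uzn26} on the matrix multiplication exponent and its dual, \eqref{eq:cev} is at most $n^{9/4+o(1)}$ for constant $t$, and reaches $n^{2+o(1)}$ at $t=n^{h/2-1}$. It never drops below $n^2$.

Under a hypothesis on unbalanced triangle detection, \eqref{eq:cev} is optimal for directed graphs, and for undirected graphs when $h$ is odd \cite{CEV24}. Even cycles in undirected graphs escape this lower bound. Indeed, Yuster and Zwick \cite{YZ97} detect a $2k$-cycle in $O(n^2)$ time. Their algorithm does not yield approximate counting through the reduction of Dell, Lapinskas and Meeks \cite{DLM22}, because that reduction needs to detect \emph{colorful} cycles, which is as hard as the directed problem.

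\begin{center}
{\em Can even cycles be approximately counted as fast as they can be detected?}
\end{center}

When $t$ is small one could try to list the cycles. Listing in $\tO(n^2+t)$ time is folklore for $4$-cycles. Jin, Vassilevska Williams and Zhou \cite{JVZ24} achieved it for $6$-cycles and asked about longer ones. Nakos, Ngo and Panayi \cite{NNP26}, who recently improved the bounds for sparse graphs, report that these are still the only known cases.

When $t$ is large one need not read the whole graph. Testing random tuples takes $\tO(n^{2k}/t)$ time, which is subquadratic only for $t>n^{2k-2}$. With degree and neighbor queries in addition to the adjacency matrix, Eden, Levi, Ron and Rubinfeld \cite{ELRR25} obtain $\tO(n/t^{1/(2k)}+m^k/t)$ time on $m$-edge graphs. This leads to a sharper question.

\begin{center}
{\em What is the complexity of approximately counting $2k$-cycles, as a function of $n$ and $t$?}
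\end{center}

\subsection{Our Contribution}

We answer both questions. For $t\geq1$, put $d=(t/n)^{1/(2k-2)}$ if $k\geq3$, and $d=\sqrt n$ if $k=2$. Define
\[
T_1=\frac{n^kd}{t},\qquad T_2=\frac{n^{k/2+1}}{\sqrt t},\qquad T_3=\frac{n^2}{t^{1/k}},\qquad
T(n,t)=\min\{n^2,\ T_1+T_2+T_3\}.
\]
Throughout, $k$ is fixed and $\tO$ hides factors polynomial in $\log n$ and $1/\eps$.

\begin{theorem}[Approximating the Number of $2k$-Cycles]\label{thm:main}
Fix $k\geq2$. Let $G$ be an undirected $n$-vertex graph, given by random access to its adjacency matrix, and let $t_G$ be its unknown number of $2k$-cycles. There is a randomized algorithm that, given $\eps\in(0,1)$, with probability at least $1-1/n^2$ returns a value in $(1\pm\eps)t_G$ within time $\tO(T(n,\max\{t_G,1\}))$.
\end{theorem}

Table~\ref{tab:regimes} spells out the bound. For $t\leq n^{k-1-\Omega(1)}$ it is at most quadratic, while the known bounds on \eqref{eq:cev} are not. From $t=n^{k-1}$ on, and already somewhat earlier, it is polynomially subquadratic. There it improves on \eqref{eq:cev} even if $\omega=2$.

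\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lll}
\toprule
\textbf{Complexity} & \textbf{Range for $k\geq3$} & \textbf{Range for $k=2$}\\
\midrule
$n^2$ & $t\leq n^{k-2+\frac{k-3}{2k-3}}$ & $t\leq\sqrt n$\\
$n^kd/t$ & $n^{k-2+\frac{k-3}{2k-3}}\leq t\leq n^{k-1-\frac1{k-2}}$ & $\sqrt n\leq t\leq n$\\
$n^{k/2+1}/\sqrt t$ & $n^{k-1-\frac1{k-2}}\leq t\leq n^k$ & $n\leq t\leq n^2$\\
$n^2/t^{1/k}$ & $t\geq n^k$ & $t\geq n^2$\\
\bottomrule
\end{tabular}
\caption{The complexity of approximately counting $2k$-cycles. For $k=3$ the second range is a single point.}
\label{tab:regimes}
\end{table}

Every row of the table is tight, and no hardness hypothesis is needed.

\begin{theorem}[Lower Bound]\label{thm:lower}
Fix $k\geq2$. For all large $n$ and all $1\leq t\leq n^{2k}$ there is an $n$-vertex graph $G_0$ with $\Theta(t)$ cycles of length $2k$ such that the following holds. Any algorithm that returns a value in $(1\pm\frac12)t_G$ with probability at least $2/3$ on every $n$-vertex graph $G$ reads $\Omega(T(n,t))$ entries of the adjacency matrix of $G_0$ with probability at least $1/4$.
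\end{theorem}

One ingredient of Theorem~\ref{thm:main} answers the question of \cite{JVZ24}.

\begin{theorem}[Listing]\label{thm:list}
For every fixed $k\geq2$, all $2k$-cycles of an undirected $n$-vertex graph $G$ can be listed deterministically in $\tO(n^2+t_G)$ time.
\end{theorem}

We do not improve \eqref{eq:cev} for directed graphs or odd cycles, where it is conditionally optimal. Theorem~\ref{thm:lower} concerns access through the adjacency matrix, and makes no claim about models with degree or neighbor queries. We have not optimized the powers of $\log n$ and $1/\eps$.

\subsection{Technical Overview}

As in \cite{CEV24}, we use color-coding \cite{AYZ95} and halve a guess for the count. Our gain comes from remembering that the guess bounds \emph{all} $2k$-cycles of $G$, including those that are not colorful.

\paragraph{I. Quadratic Time.}
Call the lexicographically first colorful path between two vertices canonical. Following the locally shortest paths of Demetrescu and Italiano \cite{DI04}, we generate the paths all of whose proper subpaths are canonical. Such paths with common ends are internally disjoint. We show that a surplus of disjoint paths can be padded into $2k$-cycles, extending an argument of \cite{JVZ24} for paths of length two. So only $O(n^2+t_G)$ paths are generated, and this gives the listing algorithm. If $t\geq n^2$, then $G$ has $O(nt^{1/(2k)})$ edges by supersaturation, and searching from $\tO(n/t^{1/(2k)})$ random vertices is enough.

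\paragraph{II. The Sampling Template.}
In sublinear time, different cycles call for different ways of sampling, and the algorithm cannot afford to work out which way suits which cycle. We therefore run a random one. When it finds a cycle, we estimate how likely that was, by rerunning the experiment with that cycle forced to survive. Weighting by the inverse probability, as in the Horvitz--Thompson estimator \cite{HT52}, removes the bias. We then only have to show that every large family of cycles is hit by some sampler.

\paragraph{III. The Samplers.}
If the spectral norm of the graph is about $t^{1/(2k)}$, we sample vertices in proportion to their degrees, as is done for eigenvalue estimation in \cite{BDDMR21}. This costs $T_3$. For $k\geq4$, a larger norm is caused by vertices whose degrees are high enough for us to find them. From each such vertex we grow two random trees of paths in opposite directions, at cost $T_2$, and test random pairs of leaves for a closing edge, at cost $T_1$. Each tree can follow a given cycle reliably only up to some point. The key fact is that for almost every cycle the two stretches meet. Lengths $4$ and $6$ need additional arguments. For $4$-cycles we keep different color classes at different rates, an idea from \cite{CEV24}; see \cite{LNP26} for the related streaming problem.

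\paragraph{Roadmap.}
Section~\ref{sec:template} gives the template. Section~\ref{sec:application} states the components and derives Theorem~\ref{thm:main} from them. Sections~\ref{sec:quadratic} and~\ref{sec:samplers} implement the components, and Section~\ref{sec:lower} proves the lower bound. Appendix~\ref{app:spectral} proves three bounds on norms and walks.

\subsection{Preliminaries}

Graphs are simple and undirected, and $h=2k$. Unless we say otherwise, a \emph{cycle} has length $h$. We write $t_G(v)$ for the number of cycles through $v$, and $\tOm(x)$ for $x/\tO(1)$. An event holds with high probability (w.h.p.) if it fails with probability at most $(\eps/n)^B$, where the constant $B$ is as large as we wish. We work in the word-RAM and treat arithmetic on probabilities as exact. Rounding them to $O(\log(n/\eps))$ bits does not affect any such statement.

For a subgraph $H$ of $G$ with adjacency matrix $A$, let $\|H\|$ be the spectral norm of $A$, and let $w_j(u)=(A^j\mathbf 1)(u)$ be the number of $j$-edge walks from $u$. We use the following immediate bounds, where degrees are taken in $H$:
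\begin{gather}
\deg(v)\leq\|H\|^2,\qquad \sum_v\deg(v)^2\leq|V(H)|\,\|H\|^2,\qquad \sum_{u\in U}w_j(u)\leq\sqrt{|U|n}\,\|H\|^j,\label{eq:norm1}\\
A^\ell(u,v)\leq\|H\|^\ell,\qquad A^\ell(u,v)\leq\sqrt{\deg(u)\deg(v)}\,\|H\|^{\ell-2}\quad(\ell\geq2).\label{eq:norm2}
\end{gather}
When an algorithm is given an induced subgraph $H$, it can test membership in $V(H)$ in constant time. A \emph{degree test} at threshold $D$ probes $\tO(1+n/D)$ random entries in the row of $v$. By Chernoff's inequality, w.h.p.\ it accepts if $\deg(v)\geq2D$ and rejects if $\deg(v)\leq D$.

We need two results from extremal graph theory.

\begin{theorem}[Simonovits; see \cite{MS16,JY20}]\label{thm:supersat}
Every $n$-vertex graph $G$ has $O(n^{1+1/k}+n\,t_G^{1/(2k)})$ edges.
\end{theorem}

\begin{theorem}[See \cite{NV05}]\label{thm:turan}
A bipartite graph with parts of sizes $a$ and $b$ and no $6$-cycle has $O((ab)^{2/3}+a+b)$ edges.
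\end{theorem}

\section{The Sampling Template}\label{sec:template}

\paragraph{Organization.}
We first reduce Theorem~\ref{thm:main} to a fixed coloring and a fixed guess. We then show how to turn samplers into an estimate.

A coloring partitions the vertices into classes $V_0,\ldots,V_{h-1}$, indexed modulo $h$. A cycle is \emph{colorful} if it can be written as $(v_0,\ldots,v_{h-1})$ with $v_i\in V_i$. A path is \emph{forward} if each of its steps goes from some $V_i$ to $V_{i+1}$. Let $c$ be the number of colorful cycles, and let $c(v)$ be the number of those that contain $v$.

\begin{proposition}\label{prop:guess}
Given a coloring and a guess $t$ with $\max\{t_G,1\}\leq t\leq n^h$, we can compute $c\pm\eps t$ w.h.p.\ in time $\tO(T(n,t))$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Proposition~\ref{prop:guess}]
Color the vertices uniformly at random, drawing each color when it is first needed. Then $0\leq c\leq t_G$ and $\E[c]=(2h/h^h)\,t_G$. By Hoeffding's inequality, averaging over $\tO(1)$ colorings gives w.h.p.\ a value $\hat t=t_G\pm\eps t/8$ for any valid guess $t$.

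Start with $t=n^h$. If $\hat t\geq t/4$, return $\hat t$. In this case $t_G\geq t/8$, so the error is at most $\eps t_G$. Otherwise $t_G\leq t/2$, and we halve $t$. If $t$ drops below $1$, return $0$. There are $O(\log n)$ guesses, all at least $t_G$, and $T$ is non-increasing in $t$.
\end{proof}

\emph{Except in Section~\ref{sec:lower}, we now fix a coloring and a guess $t$ as in Proposition~\ref{prop:guess}, and we put $\Lambda=t^{1/h}$.} It suffices to achieve error $O(\eps t)$.

\begin{definition}[Sampler]
A \emph{sampler} is a deterministic procedure that reads the adjacency matrix and the outcomes of independent biased coins. It has a \emph{domain}, which is a set of colorful cycles, and a known \emph{rate} $\theta$ with $\tOm(1/t)\leq\theta\leq1/t$. Each cycle in the domain owns $O(1)$ coins whose biases multiply to $\theta$, and is \emph{caught} if they are all heads. A coin may belong to many cycles. The sampler outputs the caught cycles. It has \emph{cost} $R\geq1$ if
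\begin{enumerate}
\item given a cycle, we can test whether it is in the domain, and identify its coins, in $\tO(R)$ time; and
\item for every $\eta=\tOm(1)$, the sampler makes $\tO(R)$ steps with probability at least $1-\eta$.
\end{enumerate}
\end{definition}

One step may ask for the next head in a list of coins of equal bias. We implement this by drawing a geometric random variable. Thus the number of steps is a function of the coin outcomes. We always verify the second condition by Markov's inequality. Since the coins are independent, we can run a sampler \emph{conditioned on catching a given cycle} by setting that cycle's coins to heads.

\begin{definition}[Cover]
A sampler \emph{hits} a family of cycles if it catches at least one of them with probability $\tOm(1)$. A set $\CC$ of colorful cycles can be \emph{covered at cost $R$} if, for every $\beta=\tOm(1)$, we can construct $\tO(1)$ samplers of cost $R$ such that every $\FF\subseteq\CC$ with $|\FF|\geq\beta t$ is hit by one of them.
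\end{definition}

The algorithm does not need to know $\CC$. By the pigeonhole principle, if each of $\tO(1)$ sets can be covered at cost $R$, then so can their union.

\begin{lemma}[Guarantees for the Template]\label{lem:template}
If the set of all colorful cycles can be covered at cost $R$, then we can compute $c\pm O(\eps t)$ w.h.p.\ in time $\tO(R)$.
\end{lemma}

\begin{proof}
Take the $J=\tO(1)$ samplers for $\beta=\eps$, and let $\eta=\tOm(1)$ be the lower bound on the hitting probability. A sampler catches at most one cycle in expectation. So there is $L=\tO(1)$ such that each sampler, with probability at least $1-\eta/2$, makes at most $LR$ steps and catches at most $L$ cycles. Call such a run \emph{clean}.

A \emph{trial} picks a sampler uniformly and runs it for at most $LR$ steps. It reports the caught cycles if the run is clean, and reports nothing otherwise. The probability that it reports $C$ is
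\[
q(C)=\frac1J\sum_j\theta_j\Pr\nolimits_j[\text{clean}\mid C\text{ is caught}],
\]
where $j$ ranges over the samplers whose domain contains $C$. Every family of at least $\eps t$ colorful cycles has total $q$-value at least $\eta/(2J)$. As $c\leq t$, fewer than $\eps t$ colorful cycles have $q(C)<q_0$, where $q_0=\eta/(2Jt)$.

Let $X$ be the sum of $1/\max\{q(C),q_0\}$ over the cycles reported in a trial. Then $c-\eps t\leq\E[X]\leq c$ and $0\leq X\leq L/q_0=\tO(t)$. Hence the mean of $\tO(1)$ trials is $c\pm2\eps t$ w.h.p.

For each reported $C$, we estimate $q(C)$ to within $\eps q_0$ by running the samplers conditioned on catching $C$. Since $\theta_j/q_0=\tO(1)$, this takes $\tO(1)$ runs of at most $LR$ steps. Using these estimates changes each term of $X$ by a factor of $1\pm O(\eps)$.
\end{proof}

We prove that families are hit by the second moment method.

\begin{claim}\label{claim:second}
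Let $\FF$ be a family of $\tOm(t)$ cycles in the domain of a sampler. Suppose that every $C\in\FF$ satisfies
\begin{equation}\label{eq:second}
\sum_{C'\in\FF}\Pr[C'\text{ is caught}\mid C\text{ is caught}]=\tO(1).
\end{equation}
Then the sampler hits $\FF$.
\end{claim}

\begin{proof}
Let $Z$ count the caught cycles of $\FF$. Then $\E[Z]=\tOm(1)$ and $\E[Z^2]=\tO(\E[Z])$. Therefore $\Pr[Z>0]\geq\E[Z]^2/\E[Z^2]=\tOm(1)$.
\end{proof}

The cycle $C$ itself and the cycles that share no coin with it contribute at most $1+\theta t\leq2$ to \eqref{eq:second}. We omit them from now on.

\section{Application: Approximating the Number of $2k$-Cycles}\label{sec:application}

In this section we prove Proposition~\ref{prop:guess}. We use four algorithmic components, which are implemented in Sections~\ref{sec:quadratic} and~\ref{sec:samplers}.

\begin{lemma}[Quadratic Time]\label{lem:quadratic}
We can compute $c\pm O(\eps t)$ w.h.p.\ in time $\tO(n^2)$.
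\end{lemma}

\begin{lemma}[Degree Sampler]\label{lem:degree}
Let $H$ be a given induced subgraph, and put $M=|E(H)|/\Lambda^2+n/\Lambda$. Let $W\subseteq V(H)$ be any set, not necessarily known, with $\|H[W]\|=\tO(\Lambda)$. The colorful cycles of $H[W]$ can be covered at cost $M^2(1+\|H\|/\Lambda)$, and also at cost $M^2+t$.
\end{lemma}

\begin{lemma}[Path Sampler]\label{lem:path}
Suppose we are given an induced subgraph $H$, a number $\lambda\geq\max\{1,\|H\|\}$, a list $U\subseteq V(H)$ and $p\in(0,1]$. The colorful cycles of $H$ that contain a vertex $u\in U$ with $c(u)\leq pt$ can be covered at cost
\[
n+n\lambda^{k-1}\sqrt{\frac{p|U|n}{t}}+\frac1t\max_{i+j=h-1}\sum_{u\in U}w_i(u)w_j(u),
\]
where walks are counted in $H$.
\end{lemma}

\begin{lemma}[$4$-Cycles]\label{lem:four}
Let $k=2$ and $\sqrt n\leq t\leq n^2$. After $\tO(T_1+T_2)$ preprocessing time, the colorful cycles can be covered at cost $T_1+T_2$.
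\end{lemma}

We also use three consequences of $t_G\leq t$, which are proved in Appendix~\ref{app:spectral}.

\begin{lemma}\label{lem:norm}
Every subgraph $H$ of $G$ with at most $\nu$ vertices and maximum degree at most $D\leq n$ satisfies $\|H\|=\tO\big(\Lambda+(\nu D^{k-2})^{1/(2k-2)}\big)$. In particular, $\|H\|=\tO(\Lambda+\sqrt\nu)$.
\end{lemma}

\begin{lemma}\label{lem:threshold}
Let $k\geq3$ and $n^{k-2}\leq t\leq n^k$. Put $D_*=\sqrt{t/n^{k-2}}$ if $k\geq4$, and $D_*=(nt)^{1/4}$ if $k=3$. For $D_*\leq D\leq n$, every subgraph $H$ of $G$ with maximum degree at most $D$ satisfies $\|H\|^k=\tO(n^{k/2-1}D)$.
\end{lemma}

\begin{lemma}\label{lem:even}
Let $k\geq3$ and $t\geq n$. In every subgraph $H$ of $G$ with $\|H\|\leq\lambda$, we have $w_i(u)=\tO(nd\lambda^{i-2})$ for all $u$ and all even $i$ with $2\leq i\leq h$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:guess} using Lemmas~\ref{lem:quadratic}--\ref{lem:even}]
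If $T_1+T_2+T_3\geq n^2$, apply Lemma~\ref{lem:quadratic}. Otherwise $t>n^{k-2}$, and $t>\sqrt n$ if $k=2$. By Lemma~\ref{lem:template}, it suffices to cover all colorful cycles at cost $T_1+T_2+T_3$.

Suppose an induced subgraph $H$ has $\|H\|=\tO(\Lambda)$. Then $|E(H)|=\tO(n\Lambda)$, so Lemma~\ref{lem:degree} with $W=V(H)$ covers its colorful cycles at cost $n^2/\Lambda^2=T_3$. For $t\geq n^k$, Lemma~\ref{lem:norm} shows that this applies to $G$ itself. Given Lemma~\ref{lem:four}, we are left with $k\geq3$ and $n^{k-2}<t<n^k$. In this range $d\geq1$, $n\leq T_2$ and $n^2/D_*\leq T_2$.

\paragraph{Cycles through high-degree vertices.}
Let $H_n=G$. For $D=n,n/2,\ldots$, as long as $D\geq D_*$, we have an induced subgraph $H_D$ of maximum degree at most $D$. Degree tests in $H_D$ give a set $U_D$ that contains all vertices of degree at least $D/2$ and none of degree at most $D/4$. Put $H_{D/2}=H_D-U_D$. All the tests together take $\tO(n^2/D_*)=\tO(T_2)$ time.

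Fix $D$. By Lemma~\ref{lem:threshold}, we know a bound $\lambda\geq\max\{1,\|H_D\|\}$ with $\lambda^k=\tO(n^{k/2-1}D)$. In particular $\lambda^2=\tO(n)$. By \eqref{eq:norm1},
\[
\sqrt{|U_D|n}\leq 4n\lambda/D.
\]
Apply Lemma~\ref{lem:path} to $H_D$ and $U_D$ with $p=1$. It covers all colorful cycles of $H_D$ that meet $U_D$. The second term of its cost is $O(n^2\lambda^k/(D\sqrt t))=\tO(T_2)$.

In the third term $i+j$ is odd, so we may assume that $i$ is even. Lemma~\ref{lem:even} gives $w_i(u)=\tO(nd\lambda^{i-2})$. This also holds for $i=0$, because $\lambda^2=\tO(n)$. By \eqref{eq:norm1},
\[
\sum_{u\in U_D}w_i(u)w_j(u)=\tO\Big(nd\lambda^{i-2}\cdot\frac{n\lambda}{D}\lambda^j\Big)
=\tO\Big(n^2d\,\lambda^{k-2}\,\frac{\lambda^k}{D}\Big)=\tO(n^kd).
\]
So the third term is $\tO(T_1)$.

It remains to cover the final graph $H_*$, whose maximum degree is below $D_*$. For $k\geq4$, Lemma~\ref{lem:threshold} gives $\|H_*\|^k=\tO(\sqrt t)$. Thus $\|H_*\|=\tO(\Lambda)$, and we are done.

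\paragraph{The remaining $6$-cycles.}
For $k=3$ we have $n<t<n^3$ and $T_2=n^{5/2}/\sqrt t$. Lemma~\ref{lem:threshold} gives a bound $\|H_*\|\leq\lambda=\tO(n^{1/4}t^{1/12})$. Let $W=\{v\in V(H_*):c(v)>t^{2/3}\}$.

Lemma~\ref{lem:path}, with $U=V(H_*)$ and $p=t^{-1/3}$, covers the colorful cycles of $H_*$ that are not contained in $W$. Its cost is at most
\[
n+\frac{n^2\lambda^2}{t^{2/3}}+\frac{n\lambda^5}{t}=\tO\Big(n+\frac{n^{5/2}}{t^{1/2}}+\frac{n^{9/4}}{t^{7/12}}\Big)=\tO(T_2).
\]
Since $|W|\leq6t^{1/3}$, Lemma~\ref{lem:norm} gives $\|H_*[W]\|=\tO(\Lambda)$. So Lemma~\ref{lem:degree} covers the colorful cycles inside $W$. By Theorem~\ref{thm:supersat},
\[
M^2=O(n^{8/3}t^{-2/3}+n^2t^{-1/3})=O(T_2).
\]
If $t\leq n^{5/3}$, then $t\leq T_2$, and we use the cost $M^2+t$. Otherwise we use the cost
\[
M^2(1+\lambda/\Lambda)=\tO(n^{35/12}t^{-3/4}+n^{9/4}t^{-5/12}).
\]
The first summand is at most $T_2$ because $t\geq n^{5/3}$, and the second because $t\leq n^3$.
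\end{proof}

\section{Implementing the Quadratic-Time Algorithm}\label{sec:quadratic}

We first derive Lemma~\ref{lem:quadratic} from the listing algorithm. Charging each copy to a vertex that lies in few copies is an idea from sublinear triangle counting \cite{ELRS17}.

\begin{proof}[Proof of Lemma~\ref{lem:quadratic} using Theorem~\ref{thm:list}]
If $t\leq n^2$, list all cycles. Otherwise $G$ has $O(n\Lambda)$ edges by Theorem~\ref{thm:supersat}. Build its adjacency lists. Dynamic programming along the colors then computes $c(v)$, and samples a uniform colorful cycle through $v$, in $\tO(n\Lambda)$ time.

Call $v$ \emph{light} if $c(v)\leq\tau$, where $\tau=t/(\eps t)^{1/h}$. Each color class has at most $(\eps t)^{1/h}$ vertices that are not light. Hence at most $\eps t$ colorful cycles have no light vertex.

Pick a uniform vertex $v$. If $c(v)>0$, sample a colorful cycle $C$ through $v$ and compute $c(u)$ for all $u\in C$. Let $X=n\,c(v)$ if $v$ is the light vertex of smallest color on $C$, and let $X=0$ in all other cases. Then $\E[X]$ is the number of colorful cycles with a light vertex. Also $X\leq n\tau$, so the variance of $X$ is at most $n\tau t$. A median of means of $\tO(1+n\tau/t)=\tO(n/\Lambda)$ samples has error at most $\eps t$ w.h.p. The total time is $\tO(n^2)$.
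\end{proof}

\subsection{Listing Even Cycles}

Let $\kappa_\ell(a,b)$ be the largest number of internally disjoint paths of length $\ell$ between $a$ and $b$ in $G$.

\begin{lemma}\label{lem:disjoint}
For every vertex $a$ and every $2\leq\ell\leq k$, we have $\sum_{b\neq a}\kappa_\ell(a,b)\leq4kn+2t_G(a)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:list} using Lemma~\ref{lem:disjoint}]
By \cite{AYZ95}, in $\tO(n)$ time we can deterministically construct $O(\log n)$ colorings such that every cycle is colorful in one of them. Duplicates can be removed by sorting, so we consider a single coloring.

Consider the forward paths within the half $V_0,\ldots,V_k$. Such a path is \emph{canonical} if it is lexicographically first among the forward paths with the same ends. Vertices and edges are canonical. Subpaths of canonical paths are canonical, since replacing a subpath by a smaller one makes the whole path smaller. A forward path of length at least two is \emph{locally canonical} if all of its proper subpaths are canonical.

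\paragraph{Counting the locally canonical paths.}
Suppose two locally canonical paths from $a$ to $b$ share an internal vertex $x$. Both consist of the canonical path from $a$ to $x$ followed by the canonical path from $x$ to $b$, so they are equal. Hence there are at most $\kappa_\ell(a,b)$ such paths of length $\ell$. By Lemma~\ref{lem:disjoint}, there are $O(n^2+t_G)$ locally canonical paths in total.

\paragraph{Generating them.}
Proceed by increasing length $\ell$. For each canonical path $P$ of length $\ell-2$, store the vertices $a$ for which $aP$ is canonical and the vertices $b$ for which $Pb$ is canonical. The locally canonical paths of length $\ell$ are exactly the resulting paths $aPb$. Group them by their ends. The first path in each group is the canonical one. There are $O(n^2)$ canonical paths, so this takes $\tO(n^2+t_G)$ time.

\paragraph{Listing all paths from $a$ to $b$.}
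We use a form of reverse search \cite{AF96}. A \emph{move} replaces a canonical subpath by another locally canonical path with the same ends. The moves out of a path can be read off the groups. In a path that is not canonical, a shortest non-canonical subpath is locally canonical. So this path is obtained by a move from a lexicographically smaller one. By induction, every forward path from $a$ to $b$ is reachable from the canonical one.

A move into a path is determined by the positions of the two ends of the replaced subpath, so each path has at most $k^2$ incoming moves. A graph search with a dictionary of visited paths therefore lists the forward paths from $a$ to $b$ in $\tO(1)$ amortized time each.

Treat the other half $V_k,\ldots,V_{h-1},V_0$ in the same way. For each pair $(a,b)\in V_0\times V_k$ that has a canonical path in both halves, list the paths in both halves and output all combinations. These are exactly the colorful cycles, and this last phase takes $\tO(n^2+c)$ time.
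\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:disjoint}]
For each $b$, fix a family $\PP_b$ of $\kappa_\ell(a,b)$ internally disjoint paths of length $\ell$ from $a$ to $b$. Build a bipartite graph $F$ on two copies of $V(G)$, joining $z$ on the left to $b$ on the right if $zb$ is the last edge of a path in $\PP_b$. Since $\ell\geq2$, the edges of $F$ correspond bijectively to the chosen paths. Repeatedly delete vertices of degree at most $2k$. This removes at most $4kn$ edges and leaves a graph $F'$.

Take an edge of $F'$ and its path $P$, which ends at a right vertex $b$. Extend $P$ from $b$ by $2(k-\ell)$ edges of $F'$ without repeating a vertex of $G$. This is possible because fewer than $2k$ vertices are used, and all degrees in $F'$ exceed $2k$. The extension ends at a right vertex $b'$ of $F'$, so $|\PP_{b'}|>2k$. Hence the interior of some path in $\PP_{b'}$ avoids all the used vertices. This path closes a cycle of length $\ell+2(k-\ell)+\ell=2k$ that contains $P$.

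A cycle contains only two paths of length $\ell$ that start at $a$. Therefore $|E(F')|\leq2t_G(a)$.
\end{proof}

\section{Implementing the Samplers}\label{sec:samplers}

\subsection{The Degree Sampler}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
The \emph{levels} are the numbers $\Lambda,2\Lambda,4\Lambda,\ldots$ that are at most $\min\{n,\Lambda^2\}$. For each vertex of $H$ and each level, fix one degree test in $H$ at that threshold. Its random bits are drawn on first use and are shared by all runs of the sampler. We condition on all tests being correct. Let $D_v$ be the largest level whose test accepts $v$, or $\Lambda$ if there is none. Then
\[
\tfrac14\min\{\deg_H(v),\Lambda^2\}\leq D_v\leq\deg_H(v)+\Lambda.
\]
We can decide whether $D_v=D$ in $\tO(n/D)$ steps, by running the tests at levels $D$ and above. Put $p_v=D_v/\Lambda^2$, so that $1/\Lambda\leq p_v\leq1$ and $\sum_vp_v\leq2M$.

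\paragraph{The sampler.}
Each vertex has a coin of bias $D/\Lambda^2$ for each level $D$. A vertex $v$ of $H$ is kept if its coin for level $D_v$ is heads. An edge $uv$ between kept vertices is kept if a coin of bias $r_{uv}=1/(\Lambda\sqrt{p_up_v})$ is heads. The sampler lists the colorful cycles of the kept graph. Along any cycle the biases multiply to $\Lambda^{-h}=1/t$.

\paragraph{Running Time.}
For each level $D$, enumerate the vertices whose coin is heads and test whether $D_v=D$. This takes $\tO(n^2/\Lambda^2)=\tO(M^2)$ expected steps. Then query all pairs of kept vertices. The expected number of kept vertices is at most $2M$, and the expected number of kept edges is
\[
\sum_{uv\in E(H)}\frac{\sqrt{p_up_v}}{\Lambda}\leq\frac{\|H\|}{\Lambda}\sum_vp_v\leq\frac{2M\|H\|}{\Lambda}.
\]
A search along the colors lists the colorful cycles through one vertex in time linear in the kept graph and the output. Doing this from every kept vertex of $V_0$ gives the first cost. Applying Theorem~\ref{thm:list} to the kept graph gives the second.

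\paragraph{Hitting.}
Fix a colorful cycle $C$ in $H[W]$ and a nonempty set $S$ of its vertices. The set $S$ cuts $C$ into arcs. A colorful cycle $C'$ that meets $C$ exactly in $S$ is caught with conditional probability
\[
\frac1t\prod_{v\in S}\frac1{p_v}\prod_{\text{arcs $uv$ of length }1}\Lambda\sqrt{p_up_v}.
\]
By \eqref{eq:norm1}, the degree of $v$ in $H[W]$ is at most $\min\{\deg_H(v),\tO(\Lambda^2)\}=\tO(\Lambda^2p_v)$. By \eqref{eq:norm2}, an arc of length $\ell\geq2$ from $u$ to $v$ can therefore be replaced inside $W$ in $\tO(\Lambda^\ell\sqrt{p_up_v})$ ways. The arc lengths sum to $h$, and each vertex of $S$ occurs twice as an end of an arc. So the cycles $C'$ in $H[W]$ with this intersection contribute $\tO(\Lambda^h/t)=\tO(1)$ to \eqref{eq:second}. Sum over $S$ and apply Claim~\ref{claim:second}.
\end{proof}

\subsection{The Path Sampler}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
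Given $\beta$, put
\[
K=2h^3/\beta,\qquad\delta=Kpt,\qquad\pi_0=1,\qquad\pi_j=\min\{1,\lambda^{k-j}/\sqrt\delta\}\quad(j\geq1).
\]
We describe the samplers whose sources are in $U\cap V_0$. The others are obtained by rotating the colors.

\paragraph{The samplers.}
There is one sampler for each $i\in\{0,\ldots,h-1\}$ with $\delta\pi_i\pi_{h-1-i}\geq1$. Its domain is the set of colorful cycles $(v_0,\ldots,v_{h-1})$ of $H$ with $v_0\in U$. Coins are indexed by their type and by a sequence of vertices. Such a cycle owns
\begin{itemize}
\item the source coin of $v_0$, of bias $p$;
\item the forward coin of $(v_0,\ldots,v_j)$, of bias $\pi_j/\pi_{j-1}$, for $1\leq j\leq i$;
\item the backward coin of $(v_0,v_{h-1},\ldots,v_{h-j})$, of bias $\pi_j/\pi_{j-1}$, for $1\leq j\leq h-1-i$;
\item the closing coin of $(v_0,\ldots,v_{h-1})$, of bias $1/(\delta\pi_i\pi_{h-1-i})$.
\end{itemize}
The rate is $p/\delta=1/(Kt)$. From each source whose coin is heads, the sampler grows paths of length $i$ in the forward direction and paths of length $h-1-i$ in the backward direction. To extend a path, it enumerates the heads among the coins of its $n$ possible extensions, and retains the extensions that follow an edge of $H$ into the correct color class. Finally, it enumerates the heads among the closing coins of all pairs of a forward and a backward path with the same source, and queries the missing edge.

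\paragraph{Running Time.}
By \eqref{eq:norm1}, the expected number of extensions examined at length $j$ in either direction is at most
\[
np\,\pi_j\sum_{u\in U}w_{j-1}(u)\leq np\,\frac{\lambda^{k-j}}{\sqrt\delta}\sqrt{|U|n}\,\lambda^{j-1}\leq n\lambda^{k-1}\sqrt{\frac{p|U|n}{t}}.
\]
The expected number of closing queries is at most $\frac1{Kt}\sum_{u\in U}w_i(u)w_{h-1-i}(u)$. This gives the stated cost.

\paragraph{Choosing where the paths meet.}
Let $\FF$ be a family of at least $\beta t$ cycles as in the lemma. After rotating the colors, we may keep at least $\beta t/h$ of them such that all have $v_0\in U$ and $c(v_0)\leq pt$. Write $v_h=v_0$. For such a cycle and $0\leq a\leq b\leq h$, let $N_{a,b}$ be the number of forward walks of length $b-a$ from $v_a$ to $v_b$ in $H$. Then $N_{a,b}\leq\lambda^{b-a}$. Enlarging the interval $[a,b]$ cannot decrease $N_{a,b}$, so also $N_{a,b}\leq c(v_0)\leq\delta$.

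Call an index $1\leq j\leq h-1$ \emph{forward-bad} if $N_{j,h}>\delta\pi_j$, and \emph{backward-bad} if $N_{0,j}>\delta\pi_{h-j}$. We discard the cycles that have a forward-bad index $j$ and a backward-bad index $j'\geq j$.

To count them, fix $j$, $j'$ and the source $u$. Badness forces $\pi_j,\pi_{h-j'}<1$, so $\pi_j\pi_{h-j'}=\lambda^{j'-j}/\delta$. Each possible prefix $(v_0,\ldots,v_j)$ extends to more than $\delta\pi_j$ colorful cycles, so there are at most $c(u)/(\delta\pi_j)$ prefixes. Similarly there are at most $c(u)/(\delta\pi_{h-j'})$ suffixes $(v_{j'},\ldots,v_h)$. A prefix and a suffix can be joined in at most $\lambda^{j'-j}$ ways. The product of these three bounds is $c(u)^2/\delta\leq c(u)/K$. In total we discard at most $h^2t/K=\beta t/(2h)$ cycles.

For a remaining cycle, let $i+1$ be its first forward-bad index, and let $i=h-1$ if there is none. Then no index up to $i$ is forward-bad, and no index above $i$ is backward-bad. We claim that
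\begin{equation}\label{eq:meet}
N_{a,h-b}\leq\delta\pi_a\pi_b\qquad\text{for all }0\leq a\leq i\text{ and }0\leq b\leq h-1-i.
\end{equation}
If $\pi_a,\pi_b<1$, then the right side equals $\lambda^{h-a-b}$. If $\pi_b=1$, then $N_{a,h-b}\leq N_{a,h}\leq\delta\pi_a$. The case $\pi_a=1$ is symmetric. This proves \eqref{eq:meet}. Taking $a=i$ and $b=h-1-i$ gives $\delta\pi_i\pi_{h-1-i}\geq1$, so sampler $i$ exists.

\paragraph{Hitting.}
At least $\beta t/(2h^2)$ remaining cycles have the same $i$. Let $C$ be one of them. Another cycle with the same source that shares exactly $a$ forward coins and $b$ backward coins with $C$ is caught with conditional probability $1/(\delta\pi_a\pi_b)$. There are at most $N_{a,h-b}$ such cycles. By \eqref{eq:meet}, the sum in \eqref{eq:second} is $O(1)$, and Claim~\ref{claim:second} applies.
\end{proof}

\subsection{Samplers for $4$-Cycles}

\begin{proof}[Proof of Lemma~\ref{lem:four}]
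Put $\Delta=\max\{\sqrt n,\sqrt t\}$ and $s=t/\Delta$. Then $1\leq s\leq\sqrt t\leq\Delta\leq n$, and the target cost is $\Theta(n^2/s)$. Lemma~\ref{lem:norm} gives $\|G\|=\tO(\sqrt n)$. So $G$ has $\tO(n^2)$ walks of length two and $\tO(n^{5/2})$ walks of length three. For $a\neq b$, let $\mu(a,b)$ be the number of common neighbors of $a$ and $b$. Then
\begin{equation}\label{eq:codeg}
\sum_{a\neq b}(\mu(a,b)-1)_+^2\leq\sum_{a\neq b}\mu(a,b)(\mu(a,b)-1)=8t_G\leq8t.
\end{equation}

\paragraph{Cycles with two adjacent hubs.}
Let $B$ be a large constant. In $\tO(n^2/\Delta)$ time, find a set $U$ of \emph{hubs} that contains all vertices of degree at least $2B\Delta$ and none of degree at most $B\Delta$. We claim that $|U|\leq n/\Delta$. Otherwise, take $N=\lceil n/\Delta\rceil\leq2n/\Delta$ hubs. An average vertex has more than $B$ neighbors among them. By convexity, the average of $\mu$ over their pairs is at least $B(B-1)\Delta^2/(4n)\geq2$. By convexity again, $t_G=\Omega(N^2B^4\Delta^4/n^2)=\Omega(B^4t)$, which is impossible for large $B$.

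Read the rows of all hubs, in $O(n^2/s)$ time. For each color $i$ we use a sampler whose domain is the set of colorful cycles with $v_i,v_{i+1}\in U$. Each forward path of length three whose middle edge joins hubs in $V_i$ and $V_{i+1}$ has a coin of bias $1/t$. We enumerate the heads, one middle edge at a time, and query the closing edges. The expected number of steps is $\tO(|U|^2+n^{5/2}/t)$. Distinct cycles share no coin, so these samplers cover the cycles with two adjacent hubs.

\paragraph{Few other cycles have a heavy edge.}
Let $K=\tO(1)$ be a parameter. Call an edge \emph{heavy} if it lies in more than $K\Delta$ colorful cycles. There are $e\leq4s/K$ heavy edges. For $v\neq x$, let $\mu'(v,x)$ count the common neighbors $u\notin U$ for which $vu$ is heavy. Let $\mu''$ count common neighbors in the graph of heavy edges.

We have $\sum\mu'=O(e\Delta)=O(t/K)$. Also $\sum(\mu'')^2\leq(2e)^2$, since a closed walk of length four is determined by its first and third directed edges. The sum $\sum\mu'(\mu'-1)$ counts cycles $(v,u,x,u')$ in which both $vu$ and $vu'$ are heavy. By Cauchy--Schwarz and \eqref{eq:codeg},
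\[
\sum_{v\neq x}\mu'(v,x)(\mu'(v,x)-1)\leq\sum_{u\neq u'}\mu''(u,u')(\mu(u,u')-1)_+=O(e\sqrt t)=O(t/K).
\]
Thus $\sum(\mu')^2=O(t/K)$. The number of cycles that contain a heavy edge with an end outside $U$ is at most $\sum\mu'\cdot(\mu-1)_+$, which is $O(t/\sqrt K)$ by Cauchy--Schwarz. Choose $K$ to make this at most $\beta t/2$. It remains to hit every family $\FF$ of $\tOm(t)$ colorful cycles with no heavy edge.

\paragraph{The vertex samplers.}
For each power of two $p\in[1/s,1]$, put $q=1/(ps)$. Keep the vertices of $V_0\cup V_2$ with probability $p$, and those of $V_1\cup V_3$ with probability $q$. Each colorful cycle also has a coin of its own, of bias $s^2/t$, so the rate is $1/t$. Query all kept pairs with consecutive colors. List the kept paths of length two between $V_0$ and $V_2$, and match them by their ends to find the kept colorful cycles. The expected number of steps is $\tO(n+n^2pq+n^2p^2q+t/s^2)=\tO(n^2/s)$.

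\paragraph{Hitting.}
The \emph{weight} of a pair $a,b$ of opposite vertices on a cycle is
\[
\max\{c(a)/t,\ c(b)/t,\ \mu(a,b)/\sqrt t\},
\]
which lies in $[t^{-1/2},2]$. Pass to a subfamily, still of size $\tOm(t)$, in which the weight of $v_0,v_2$ is in $[p_0,2p_0]$, the weight of $v_1,v_3$ is in $[q_0,2q_0]$, and each of the two maxima is always attained by the same term. For any $x>0$, there are $O(1/x)$ vertices with $c(v)\geq xt$. By \eqref{eq:codeg}, there are $O(1/x^2)$ pairs with $\mu\geq\max\{2,x\sqrt t\}$. We distinguish three cases.
\begin{itemize}
\item If both maxima are attained at vertices, then these two vertices span an edge that is not heavy. Hence $|\FF|=O(K\Delta/(p_0q_0))$.
\item If exactly one is attained at a vertex, say the first, choose that vertex, then the pair $v_1,v_3$, and then a common neighbor of this pair. Hence $|\FF|=O(p_0^{-1}q_0^{-2}\cdot q_0\sqrt t)=O(\sqrt t/(p_0q_0))$.
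\item If neither is attained at a vertex, then $|\FF|=O(1/(p_0q_0)^2)$.
\end{itemize}
In all cases $p_0q_0=\tO(1/s)$. So the sampler whose $p$ is closest to $p_0$ has $p_0=\tO(p)$ and $q_0=\tO(q)$.

Fix $C\in\FF$. A cycle that meets $C$ in a nonempty proper subset $S$ is caught with conditional probability $1/(t\rho_S)$, where $\rho_S$ is the probability that all of $S$ is kept. So it suffices to show that $S$ lies in $\tO(t\rho_S)$ colorful cycles. Up to symmetry there are four cases. For $\{v_0\}$ the number is $c(v_0)=\tO(tp)$. For $\{v_0,v_1\}$ it is at most $K\Delta=Ktpq$. For $\{v_0,v_2\}$ it is at most $\mu(v_0,v_2)^2=\tO(tp^2)$. For $\{v_0,v_1,v_2\}$ it is at most $\mu(v_0,v_2)=\tO(p\sqrt t)$, and $p\sqrt t\leq pt/s=tp^2q$. Claim~\ref{claim:second} completes the proof.
\end{proof}

\section{Unconditional Lower Bound}\label{sec:lower}

In this section $t$ is the parameter of Theorem~\ref{thm:lower}. Each term of $T$ comes from hiding a few edges that multiply the number of cycles.

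\begin{claim}\label{claim:hide}
Let $G'$ have at most $n/2$ vertices and at most $t$ cycles. Let $E'$ be a random set of non-edges of $G'$ that contains each pair with probability at most $q$, and suppose that $G'+E'$ always has at least $7t$ cycles. Then the conclusion of Theorem~\ref{thm:lower} holds with the bound $\Omega(1/q)$.
\end{claim}

\begin{proof}
On the remaining vertices place the largest clique that fits and has at most $t$ cycles, or a single cycle if that clique has none. The resulting graph $G_0$ has between $\Omega(t)$ and $2t$ cycles. The valid outputs on $G_0$ are at most $3t$, and those on $G_0+E'$ are at least $3.5t$.

Run the algorithm on both graphs with the same random bits. The outputs differ with probability at least $1/3$, and they can differ only if the run on $G_0$ queries a pair of $E'$. That run is independent of $E'$. So its first $\lfloor1/(12q)\rfloor$ queries meet $E'$ with probability at most $1/12$, and with probability at least $1/4$ it makes more queries than that.
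\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
It suffices to prove the bound $\Omega(\min\{n^2,T_i\})$ for an index $i$ that maximizes this quantity up to a constant factor. If $t=\Omega(n^{2k})$, then $T=O(1)$, and the claim only says that the algorithm must read something. So we assume that $t/n^{2k}$ is below a small constant.

\paragraph{The term $T_3$: hiding a clique.}
Let $G'$ be the empty graph on $\lfloor n/2\rfloor$ vertices. Let $E'$ be a clique on a random set of $\Theta(t^{1/(2k)})$ vertices, large enough to have $7t$ cycles. Then $q=O(t^{1/k}/n^2)$.

For $t=\Omega(n^k)$ we have $T_1,T_2=O(T_3)$. So from now on we assume that $t/n^k$ is below a small constant.

\paragraph{The term $T_2$: hiding the edges of one vertex.}
We blow up alternate vertices of a path, a construction familiar from generalized Tur\'an problems \cite{GS20}. Let $N=\lfloor n/(4k)\rfloor$. Take disjoint sets $X_0,\ldots,X_{k-1},Y$ of size $N$ and further vertices $u_1,\ldots,u_{k-1}$. Join $u_i$ to all of $X_{i-1}\cup X_i$, and call this graph $Q$. Its blocks are single edges and, for $k\geq3$, copies of $K_{2,N}$. So it has no $2k$-cycle.

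Let $G'=Q$ and $r=\lceil\sqrt{7t/N^{k-2}}\,\rceil\leq N$. Let $E'$ join a random $y\in Y$ to $r$ random vertices of $X_0$ and $r$ random vertices of $X_{k-1}$. This creates $r^2N^{k-2}\geq7t$ cycles of the form
\begin{equation}\label{eq:form}
(y,\,x_0,\,u_1,\,x_1,\,\ldots,\,u_{k-1},\,x_{k-1}),\qquad x_i\in X_i.
\end{equation}
Here $1/q=N^2/r=\Omega(\min\{n^2,T_2\})$.

\paragraph{The term $T_1$: hiding scattered edges.}
For $t\leq n^{k-2}$, the previous case already gives $\Omega(n^2)$. For $k=3$ and $t\geq n$ we have $T_1\leq T_2$. Two cases remain.

Let $k\geq4$ and $t>n^{k-2}$, so that $n^{\Omega(1)}\leq d\leq\sqrt n$. Add to $Q$ each edge between $X_{k-1}$ and $Y$ independently with probability $d/(2N)$. Every $2k$-cycle then lies in $\{u_{k-1}\}\cup X_{k-1}\cup Y$. Counting separately the cycles that use and avoid $u_{k-1}$, their expected number is at most
\[
N(d/2)^{2k-2}+(d/2)^{2k}\leq t/32.
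\]
By the Markov and Chernoff inequalities, some outcome $G'$ has at most $t$ cycles and gives every $y\in Y$ at least $d/4$ neighbors. Adding any pair in $Y\times X_0$ creates at least $dN^{k-2}/4$ cycles of the form \eqref{eq:form}. Let $E'$ consist of $r=\lceil28t/(dN^{k-2})\rceil\leq N^2$ random such pairs. Then $1/q=N^2/r=\Omega(\min\{n^2,T_1\})$.

Finally let $k=2$. We may assume $t\leq n$, since otherwise $T_1\leq T_2$. Let $G'$ be the incidence graph of a projective plane of prime order $\rho=\Theta(\sqrt n)$, with at most $n/2$ vertices. It has no $4$-cycle. Each of its $\Theta(n^2)$ non-incident point--line pairs is joined by $\rho+1$ paths of length three. Let $E'$ consist of $\lceil7t/\rho\rceil$ random such pairs. Then $1/q=\Omega(\min\{n^2,n^{5/2}/t\})$.
\end{proof}

\appendix
\section{Some Spectral Tools}\label{app:spectral}

Recall that $t\geq\max\{t_G,1\}$ and $\Lambda=t^{1/(2k)}$. The first claim is a version of Janzer's bound on degenerate closed walks \cite{Jan23}; see also \cite{KLLT24}. We include its short proof.

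\begin{claim}\label{claim:trace}
If a subgraph $F$ of $G$ has $m\geq1$ edges and maximum degree at most $\Delta$, then $\|F\|^{2k}=O(t+m\Delta^{k-1})$.
\end{claim}

\begin{proof}
Let $A$ be the adjacency matrix of $F$, with eigenvalues $\lambda_i$ and orthonormal eigenvectors $\phi_i$. Put $s_j=\tr A^{2j}$ and $M_j(v)=\sum_i|\lambda_i|^j\phi_i(v)^2$. By H\"older's inequality, for $2\leq j\leq2k-2$,
\[
A^j(v,v)A^{2k-j}(v,v)\leq M_j(v)M_{2k-j}(v)\leq M_2(v)M_{2k-2}(v)\leq\Delta A^{2k-2}(v,v).
\]
So at most $\Delta s_{k-1}$ closed walks of length $2k$ have the same vertex at two given positions. At most $4kt$ closed walks of length $2k$ repeat no vertex. Hence $s_k\leq4kt+2k^2\Delta s_{k-1}$.

It follows that $s_k\leq8kt$ or $s_k/s_{k-1}\leq4k^2\Delta$. The ratios $s_j/s_{j-1}$ are non-decreasing by Cauchy--Schwarz. So in the second case $s_k\leq(4k^2\Delta)^{k-1}s_1$, where $s_1=2m$. Finally, $\|F\|^{2k}\leq s_k$.
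\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
We split the edges of $H$ into $O(\log n)$ \emph{pieces}. For $\Delta=D,D/2,\ldots$, the current graph has maximum degree at most $\Delta$. Call its vertices of degree greater than $\Delta/2$ \emph{centers}. Remove all edges that meet a center, and let them form a piece $F$. If there are $N\geq1$ centers, then $|E(F)|\leq N\Delta$, and Claim~\ref{claim:trace} gives
\begin{equation}\label{eq:piece}
\|F\|^{2k}=O(t+N\Delta^k).
\end{equation}
By \eqref{eq:norm1}, $N\Delta^2\leq4\nu\|F\|^2$. Thus $\|F\|^{2k}=O(t)$ or $\|F\|^{2k-2}=O(\nu D^{k-2})$. The triangle inequality over the pieces completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
The desired bound is $\|H\|=\tO(\sqrt n\,(D/n)^{1/k})$. For $k\geq4$ it follows from Lemma~\ref{lem:norm}. Indeed, $\Lambda\leq\sqrt n\,(D/n)^{1/k}$ is equivalent to $D\geq D_*$. Moreover
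\[
(nD^{k-2})^{1/(2k-2)}=\sqrt n\,(D/n)^{(k-2)/(2k-2)},
\]
and $(k-2)/(2k-2)\geq1/k$ for $k\geq4$.

Let $k=3$. The assumptions $n\leq t\leq n^3$ and $D^4\geq nt$ imply
\begin{equation}\label{eq:three}
\max\{t,\ n^2,\ (n^4tD^2)^{1/3}\}\leq nD^2.
\end{equation}
Split $H$ into pieces as above. Fix a piece and put $m=N\Delta$. By \eqref{eq:piece}, it suffices to show that $m\Delta^2=O(nD^2)$.

By choosing a random subset of the centers, we find a set $L$ of centers with at least $m/8$ edges to its complement. In this bipartite graph, keep each vertex outside $L$ with probability $q=\min\{1,\frac14\sqrt{m/t}\}$. Then delete one edge from each surviving $6$-cycle. Each $6$-cycle has three vertices outside $L$, so at least $mq/8-tq^3\geq mq/16$ edges remain in expectation. Theorem~\ref{thm:turan} and Jensen's inequality give
\[
mq=O\big(nq+N+(Nnq)^{2/3}\big).
\]
If the first term is largest, then $m\Delta^2=O(nD^2)$. If the second is largest, then $\Delta q=O(1)$. This gives $m\Delta^2=O(n)$ when $q=1$, and $m\Delta^2=O(t)$ otherwise. If the third is largest, then $m\Delta^2q=O(n^2)$. This gives $m\Delta^2=O(n^2)$ when $q=1$, and $(m\Delta^2)^3=O(n^4t\Delta^2)$ otherwise. In each case \eqref{eq:three} completes the proof.
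\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:even}]
Let $A$ be the adjacency matrix of $H$, and let $\Delta\leq\min\{n,\lambda^2\}$ be its maximum degree. We first show that for every vertex $v$, with unit vector $e_v$,
\begin{equation}\label{eq:split}
A^2e_v=f+g\qquad\text{with}\qquad\|f\|_1=\tO(\Delta),\quad\|g\|_2=\tO(\sqrt n\,d).
\end{equation}
Let $X$ be the neighborhood of $v$. The entry of $A^2e_v$ at $y$ is the number of neighbors of $y$ in $X$. Partition the support into $O(\log n)$ sets, on each of which the entries agree up to a factor of two. Fix one such set $Y$, and let $m$ be the sum of its entries. The restriction to $Y$ has $\ell_1$-norm $m$ and $\ell_2$-norm at most $2m/\sqrt{|Y|}$. If $m\leq16k|X|$, we add it to $f$. Otherwise we add it to $g$, and we must show that $m/\sqrt{|Y|}=O(\sqrt n\,d)$. This is clear if $m\leq16k|Y|$, because $d\geq1$.

So assume that $m>16k\max\{|X|,|Y|\}$. Consider the $m$ edges between disjoint copies of $X$ and $Y$. Repeatedly delete vertices of $X$ of degree below $m/(4|X|)$ and vertices of $Y$ of degree below $m/(4|Y|)$. At least $m/2$ edges remain, and both thresholds exceed $4k$. At least $m/2-|X|\geq m/4$ remaining edges $x_1y_1$ have $y_1\neq v$.

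Extend each such edge greedily to a path $x_1,y_1,\ldots,y_{k-1},x_k$ that avoids $v$ and repeats no vertex of $G$. At each step at least half of the neighbors are available. Together with $v$, each path forms a $2k$-cycle, and each cycle arises at most twice. Therefore
\[
2t\geq\frac m4\Big(\frac m{8|Y|}\Big)^{k-1}\Big(\frac m{8|X|}\Big)^{k-2}.
\]
As $|X|\leq n$, we get $m/\sqrt{|Y|}=O((tn^{k-2})^{1/(2k-2)})=O(\sqrt n\,d)$. This proves \eqref{eq:split}.

By linearity, $A^2z$ splits as in \eqref{eq:split} for every vector $z$, with both bounds multiplied by $\|z\|_1$. Also, $A^2$ multiplies $\ell_2$-norms by at most $\lambda^2$, and $\Delta\leq\lambda^2$. By induction on $j\leq k$, we obtain $A^{2j}e_u=f_j+g_j$ with $\|f_j\|_1=\tO(\Delta^j)$ and $\|g_j\|_2=\tO(\sqrt n\,d\lambda^{2j-2})$. Since $\Delta^j\leq n\lambda^{2j-2}$,
\[
w_{2j}(u)\leq\|f_j\|_1+\sqrt n\,\|g_j\|_2=\tO(nd\lambda^{2j-2}).\qedhere
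\]
\end{proof}

\end{document}
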